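\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}
\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\HH{\mathcal H}\def\DD{\mathcal D}\def\EE{\mathcal E}
\def\eps{\varepsilon}

\begin{document}

\title[Global analytic hypoellipticity of sums of squares]
{Sharp Conditions for the Global Analytic Hypoellipticity of Sums of Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a H\"ormander sum of squares on a torus is globally analytic
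hypoelliptic if its principal symbol dominates its own Poisson bracket with
an elliptic weight. This extends a theorem of Bove and Chinni, and for two
families of operators the condition is also necessary. We then decide whether
Hamilton leaves of the Poisson--Treves strata lying along the cotangent fibers
are the only obstruction. In dimension two they are: the Treves conjecture
holds there, locally and globally. In every higher dimension they are not.
\end{abstract}
\maketitle

\section{Introduction}

Let $X_1,\dots,X_N$ be vector fields with real valued, real analytic
coefficients on the torus $\T^d$, let $D=-i\partial$, and put
\begin{equation}\label{sos}
P=\sum_{j=1}^N X_j(z,D)^2 .
\end{equation}
Every sum of squares in this paper satisfies H\"ormander's condition:
\begin{itemize}
\item[\textbf{(H)}] At each point the $X_j$ and their iterated brackets span
the tangent space.
\end{itemize}
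Thus $u$ is smooth if $Pu$ is \cite{H}. We ask when analyticity is inherited
in the same way.

\begin{definition}
For $s\ge1$, $G^s(\T^d)$ is the space of functions whose Fourier coefficients
are $O(e^{-\eps|\zeta|^{1/s}})$ for some $\eps>0$. An operator $P$ is
\emph{globally $G^s$ hypoelliptic} if every distribution $u$ with
$Pu\in G^s(\T^d)$ lies in $G^s(\T^d)$. For $s=1$ we say \emph{globally
analytic hypoelliptic}.
\end{definition}

The periodic M\'etivier operator $D_t^2+\sin^2t\,D_y^2+(\sin y\,D_y)^2$ is not
globally analytic hypoelliptic \cite{Me,T2}. Positive results for operators
that are elliptic transversally to a torus action go back to Cordaro and
Himonas \cite{CH} and Christ \cite{C1}. Bove and Chinni \cite{BC} went beyond
transversal ellipticity. In the variables
$(t',t'',x)\in\T^{n'}\times\T^{n-n'}\times\T^m$, their first $n'$ fields are
a frame of $\T^{n'}$, and the others are
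\begin{equation}\label{bc}
X_j=a_j(t')D_{t_{q(j)}}+\sum_{k=1}^m b_{jk}(t)D_{x_k},\qquad n'<q(j)\le n .
\end{equation}
They prove global analytic hypoellipticity if for each $i=n'+1,\dots,n$ there
is $\lambda_i\in q^{-1}(i)$ with
\begin{equation}\label{bcest}
\sum_{j,k}|b_{jk}|\le C|a_{\lambda_i}|
\qquad\text{and}\qquad \sum_j|a_j|\le C|a_{\lambda_i}| .
\end{equation}
Braun Rodrigues and Chinni \cite{BRC} treat operators with nonnegative
characteristic form, under stronger inequalities of the same kind.

Both papers suggest that global analyticity can fail only when, as for
M\'etivier's operator, a Hamilton leaf lies along a cotangent fiber. Treves
\cite{T1,T2} divides the characteristic variety into \emph{Poisson strata}. On
each of them the rank of the symplectic form and the length of the shortest
nonzero Poisson bracket of the $X_j$ are constant. The \emph{Hamilton leaves}
are the leaves of the null foliations of the strata. His local conjecture is
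that $P$ is analytic hypoelliptic exactly when all strata are symplectic. The
global version allows relatively compact leaves.

The local conjecture fails in dimension $d\ge4$ \cite{ABM}, but the periodic
version of that counterexample is globally analytic hypoelliptic \cite{BC}.
For $d=2$ sufficiency follows from a theorem of \=Okaji \cite{O,CoHa}.
Christ \cite{C2} proved necessity for generic pairs of vector fields and in
various special cases.

\medskip
Our positive result concerns operators with analytic coefficients of the form
\begin{equation}\label{gen}
P=\sum_{j,k}D_ja_{jk}(z)D_k+ib(z,D)+c(z),\qquad
p(z,\zeta)=\sum_{j,k}a_{jk}\zeta_j\zeta_k\ge0 .
\end{equation}
Here $(a_{jk})$ is real and symmetric, and $b(z,\zeta)$ is real and linear in
$\zeta$. We make two assumptions.
\begin{itemize}
\item[\textbf{(1)}] $P+\Lambda$ is hypoelliptic for all $\Lambda\in\R$, and
$\|v\|_\delta\le C(\|P^*v\|_0+\|v\|_0)$ for some $\delta>0$ and all smooth $v$.
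\item[\textbf{(2)}] There is a positive function
$\phi(\zeta)\in C^\infty(\R^d\setminus0)$, homogeneous of degree one, such that
\[
|\{\phi,p\}|+|\{\phi,b\}|^2\le Cp .
\]
\end{itemize}
For a sum of squares, \textbf{(1)} follows from \textbf{(H)}. Moreover
$b^2\le Cp$, and then the condition on $b$ follows from the condition on $p$
(see Section \ref{s:transl}).

\begin{remark}\label{tube}
Write $z=(t',t'',x)$ and $\zeta=(\tau',\tau'',\xi)$. Suppose that $p$ and $b$
are independent of $x$, that $p(t,\tau',0,0)>0$ for $\tau'\ne0$, and that for
some $\kappa>0$
\begin{equation}\label{cone}
|\nabla_{t''}p|+|\nabla_{t''}b|^2\le Cp\qquad\text{when }|\xi|\le\kappa|\tau''| .
\end{equation}
Then \textbf{(2)} holds. Indeed, take a smooth positive homogeneous function of
$(\tau'',\xi)$ equal to $|\xi|$ for $|\xi|\ge\kappa|\tau''|/2$, and modify it in
a cone around $\tau''=\xi=0$ where $p$ is elliptic. By Lemma \ref{bern} below,
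\eqref{cone} holds as soon as, for $|\xi|\le\kappa|\tau''|$, we have $b^2\le Cp$
and $p$ is comparable to a function independent of $t''$.
\end{remark}

\begin{example}\label{ex1}
For the fields \eqref{bc}, replace \eqref{bcest} by
\begin{equation}\label{weak}
\sum_{j,k}|b_{jk}|\le C\sum_{q(j)=i}|a_j|,\qquad i=n'+1,\dots,n .
\end{equation}
Put $p_0=|\tau'|^2+\sum a_j^2\tau_{q(j)}^2$. Then
$b_{jk}^2|\tau''|^2\le Cp_0$, so $p\asymp p_0$ for $|\xi|\le\kappa|\tau''|$ if
$\kappa$ is small. Hence \textbf{(2)} holds. No comparison between the $a_j$ is
needed, which covers the case left open in \cite[Example 5]{BC}.
\end{example}

\begin{example}
The operators of \cite{BRC} satisfy \textbf{(1)} by \cite{OR}. Either they have
no variables $t''$, as in \cite{CH}, or their hypothesis (A3) gives
$p\asymp|\tau'|^2+a_{nn}(t')|\tau''|^2$ and $b^2\le Cp$ for
$|\xi|\le\kappa|\tau''|$. (To pass to the form \eqref{gen}, use
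$|\nabla F|^2\le CF$ for $F\ge0$.) So they satisfy \textbf{(2)}.
\end{example}

\begin{example}
Let $P=\sum_{j=1}^d a_j(z_1,\dots,z_{j-1})^2D_j^2$, with $a_1=1$,
$a_d\not\equiv0$ and $|a_{j+1}|\le C|a_j|$. Lemma \ref{bern} gives
$|\partial_{z_i}p|\le Ca_i^2|\zeta|^2$. So \textbf{(2)} holds for a smoothed
maximum norm $\phi$ with $\partial_{\zeta_i}\phi=0$ near $\zeta_i=0$. Here
there can be arbitrarily many levels of degeneracy.
\end{example}

\begin{theorem}\label{th1}
An operator \eqref{gen} satisfying {\bf(1)} and {\bf(2)} is globally analytic
hypoelliptic, and globally $G^s$ hypoelliptic for every $s>1$. In particular,
the theorem of Bove and Chinni holds with \eqref{weak} in place of
\eqref{bcest}.
\end{theorem}

The remaining hypothesis cannot be dropped. For the following operators, whose
fields are of the form \eqref{bc}, it is the exact condition.

\begin{theorem}\label{th2}
On $\T^{n'}_t\times\T_y\times\T_x$ let
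\[
P=-\Delta_t+A(t)D_y^2+V(t,y)D_x^2 ,
\]
where $A,V\not\equiv0$ are finite sums of squares of real analytic functions.
Assume either
\begin{itemize}
\item[(a)] $V=E(t)+B(t)\sin^2y$ with $E,B\ge0$, or
\item[(b)] $n'=1$.
\end{itemize}
Then $P$ is globally analytic hypoelliptic if and only if
\begin{equation}\label{harn}
|\partial_yV|\le C(A+V).
\end{equation}
\end{theorem}

Sufficiency is immediate, since \eqref{harn} implies \eqref{cone}. We turn to
the question of the Hamilton leaves.

\begin{theorem}\label{th3}
Let $d\ge3$, and let $2\le r\le l<q$ be integers. On $\T^{d-1}_t\times\T_y$ put
\begin{gather*}
P=-\Delta_t+A(t)D_y^2+B(t)(\sin y\,D_y)^2,\\
A=(\sin t_1)^{2(q-1)}+\sum_{i=2}^{d-1}(\sin t_i)^{2(r-1)},\qquad
B=(\sin t_1)^{2(l-1)} .
\end{gather*}
The characteristic variety of $P$ is a symplectic manifold, and its components
are the Poisson strata. Nevertheless, $P$ is globally $G^s$ hypoelliptic if and
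only if $s\ge s_0$, where
\[
\frac1{s_0}=\frac1r+\frac{r-1}{r}\,\frac{l-1}{q-1}<1 .
\]
\end{theorem}

So the global Treves conjecture is false for all $d\ge3$, and the local one is
false already for $d=3$. In that dimension $P$ is a periodic form of a
candidate counterexample described by Bove and Mughetti \cite{BM1}. The
exponent is the one found in \cite{ABM}.

On a surface, let the \emph{type} $m(z)$ be the least length of brackets needed
to span the tangent space at $z$. Call a strict local maximum of $m$ a
\emph{M\'etivier point}. The normal form of Section \ref{s:two} shows that the
characteristic half-lines over such points are strata, hence Hamilton leaves
along a fiber, and that all other strata are symplectic.

\begin{theorem}\label{th4}
For a sum of squares \eqref{sos} on a real analytic surface $M$, for instance
$\T^2$, the following are equivalent:
\begin{itemize}
\item[(i)] there is no M\'etivier point;
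\item[(ii)] $P$ is analytic hypoelliptic in every open subset of $M$;
\item[(iii)] $u\in\mathcal D'(M)$ and $Pu\in C^\omega(M)$ imply
$u\in C^\omega(M)$.
\end{itemize}
\end{theorem}

The scaling in the proof of Theorem \ref{th4}, the reduction to a nonlinear
eigenvalue problem, and the study of that problem through an entire Wronskian
are due to Christ \cite{C2}. We prove the reduction for any number of fields,
and we show that an eigenvalue always exists. The recent preprint \cite{BM2},
whose text was not available to us, concerns the Gevrey regularity of sums of
two squares in two variables.

We do not characterize global analytic hypoellipticity for all fields
\eqref{bc}. Also, \cite{BC} leaves the stratification unspecified, and Theorem
\ref{th3} does not exclude a criterion based on one finer than that of Treves.

\section{Proof of Theorem \ref{th1}}

We conjugate $P$ by an exponential weight and show that the change is small
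compared with the energy
$\EE(v)=\sum\langle a_{jk}D_kv,D_jv\rangle$.

\subsection{Complex translations}\label{s:transl}
The following Bernstein inequality is of a known type; see \cite{FY}.

\begin{lemma}\label{bern}
Let $F(\theta,w)$ be real analytic on $\R\times\R^n$, and let $W\subset\R^n$ be
compact. There are $\rho,C>0$ such that
\[
\sup_{\theta\in\C,\ |\theta|\le\rho}|F(\theta,w)|
\le C\sup_{-1\le\theta\le1}|F(\theta,w)|,\qquad w\in W .
\]
\end{lemma}

\begin{proof}
It is enough to work near one point $w_0$. Let $F$ be holomorphic and bounded
on $\{|\theta|<2\rho\}\times\Omega$, where $w_0\in\Omega$ and $\rho<1$. The germs
$F(\theta,\cdot)$, $-\rho<\theta<\rho$, generate an ideal $I$ of the local ring
$(\mathcal O_{w_0},\mathfrak m)$. Finitely many of them, $F(\theta_i,\cdot)$,
already generate $I$. The class of $F(\theta,\cdot)$ in the finite dimensional
space $\mathcal O_{w_0}/(I+\mathfrak m^j)$ is holomorphic in $\theta$ and
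vanishes for small real $\theta$. By Krull's theorem $F(\theta,\cdot)\in I$ for
$|\theta|<2\rho$. Cartan's division theorem with bounds \cite[II.D.2]{GR} gives
$F(\theta,\cdot)=\sum h_iF(\theta_i,\cdot)$ on a fixed neighborhood of $w_0$,
with $|h_i|\le C\sup_\Omega|F(\theta,\cdot)|\le C'$.
\end{proof}

Let $v=\nabla\phi(\zeta)$. For $-1\le\theta\le1$, \textbf{(2)} and Gronwall's
inequality give
\[
p(z+\theta v,\zeta)\le Cp(z,\zeta),\qquad
|b(z+\theta v,\zeta)-b(z,\zeta)|\le Cp(z,\zeta)^{1/2}.
\]
If $b^2\le Cp$, the second inequality follows from the first. Apply Lemma
\ref{bern} with $w=(z,\zeta,v)$, $|\zeta|=1$, and then Schwarz's lemma. For
complex $|\theta|\le\rho$ we obtain
\begin{equation}\label{transl}
\begin{aligned}
|p(z+\theta v,\zeta)-p(z,\zeta)|&\le C|\theta|\,p(z,\zeta),\\
|b(z+\theta v,\zeta)-b(z,\zeta)|&\le C|\theta|\,p(z,\zeta)^{1/2}.
\end{aligned}
\end{equation}

\subsection{The conjugated operator}
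Fix $s\ge1$ and $\chi\in C_0^\infty(\R;[0,1])$ equal to $1$ near $0$. For small
$\eps>0$ and large $N$ put
\[
\psi(\zeta)=\eps\int_0^{\phi(\zeta)^{1/s}}\chi(t/N)(1-\chi(t))\,dt .
\]
This function is constant for large $|\zeta|$. With constants independent of
$\eps$ and $N$,
\begin{equation}\label{psi}
|\partial^\beta\psi|\le C_\beta\eps\langle\zeta\rangle^{1-|\beta|},\qquad
\nabla\psi=\theta(\zeta)\nabla\phi,\qquad
|\theta|\le C\eps\langle\zeta\rangle^{1/s-1}.
\end{equation}

Let $\Op$ denote Weyl quantization. Let $a=\sum_k a_k(\zeta)e^{ikz}$ be a
polynomial of degree at most two in $\zeta$ with analytic coefficients. The
Weyl symbol of $e^{\psi(D)}\Op(a)e^{-\psi(D)}$ is
\[
\sum_k a_k(\zeta)e^{ikz}e^{\psi(\zeta+k/2)-\psi(\zeta-k/2)} .
\]
By Taylor's formula and Peetre's inequality,
$\psi(\zeta+k/2)-\psi(\zeta-k/2)-k\cdot\nabla\psi(\zeta)$ lies in $S^{-2}$, with
seminorms of polynomial growth in $k$. Both $k\cdot\nabla\psi$ and the
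difference of the values of $\psi$ are $O(\eps|k|)$, while the coefficients of
$a_k$ decay exponentially. So for small $\eps$ the symbol equals
$a(z-i\nabla\psi,\zeta)$ modulo a bounded subset of $S^0$.

Now $P-\Op(p+ib)$ is multiplication by an analytic function. Hence
$e^{\psi(D)}Pe^{-\psi(D)}=P+\Op(R)$, where $R$ is bounded in $S^2$ and
\begin{equation}\label{R}
R=(p+ib)(z-i\nabla\psi,\zeta)-(p+ib)(z,\zeta)+O(1).
\end{equation}
By \eqref{transl}, $|R|\le C\eps p+C$.

The Fefferman--Phong inequality \cite{FP} says that nonnegative symbols in a
bounded subset of $S^2$ give operators uniformly bounded below. Applying it to
$C\eps p+C\pm\re R$ and $C\eps p+C\pm\im R$, we get
\begin{equation}\label{form}
|\langle\Op(R)v,v\rangle|\le C\eps\,\EE(v)+C\|v\|_0^2 .
\end{equation}

\subsection{End of the proof}
Let $Pu\in G^s$. Then $u$ and $U=e^{\psi(D)}u$ are smooth. For a fixed small
$\eps$, the function $F=e^{\psi(D)}Pu=(P+\Op(R))U$ is bounded in $L^2$ uniformly
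in $N$. Put $\|v\|_\EE^2=\EE(v)+\|v\|_0^2$, and choose $\Lambda$ so that
$\re\langle(P+\Lambda)v,v\rangle\ge\|v\|_\EE^2$. By \eqref{form},
\[
\|U\|_\EE\le C(\|F\|_0+\|U\|_0).
\]
Let $g=(P^*+\Lambda)v$ with $v$ smooth. By \textbf{(1)},
$\|v\|_\EE^2\le\|g\|_{-\delta}\|v\|_\delta\le C\|g\|_{-\delta}\|g\|_0$.
Polarizing \eqref{form}, we find
\begin{align*}
|\langle U,g\rangle|&=|\langle F+\Lambda U-\Op(R)U,v\rangle|\\
&\le C(\|F\|_0+\|U\|_0)\,\|g\|_{-\delta}^{1/2}\|g\|_0^{1/2}.
\end{align*}
Such $g$ are dense in $L^2$, because $P+\Lambda$ is hypoelliptic and injective
on smooth functions. Letting $g\to U$ gives
$\|U\|_0\le\|F\|_0+C\|U\|_{-\delta}$. Separating high and low frequencies, we
have $C\|U\|_{-\delta}\le\frac12\|U\|_0+C'\|u\|_0$. So $\|U\|_0$ stays bounded as
$N\to\infty$. Therefore $e^{\eps\phi(D)^{1/s}}u\in L^2$, and $u\in G^s$. \qed

\section{Proof of Theorems \ref{th2}(a) and \ref{th3}}

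In both cases the Fourier coefficients in $y$ satisfy a system that has a
maximum principle.

\subsection{A lower bound}
Let $B\ge0$, $B\not\equiv0$, and $W_k\ge0$ be smooth functions on a torus. Let
$\rho_k>0$, $c_0=0$, and $c_k>0$ for $k\ge1$. Assume that $W_k,\rho_k,c_k$ grow
at most polynomially in $k$. Write
$(\DD v)_k=c_{k+1}(v_{k+1}-v_k)-c_k(v_k-v_{k-1})$.

\begin{lemma}\label{pos}
Let $v_k$ be real smooth functions, rapidly decreasing in $k$ together with
their derivatives, such that
\begin{equation}\label{chain}
\rho_k(-\Delta+W_k)v_k-B(\DD v)_k=\delta_{k0},\qquad k\ge0 .
\end{equation}
Let $\Omega$ be a box with $B>0$ on $\overline\Omega$, let $\mu$ be its first
Dirichlet eigenvalue, and put $\nu_k=\rho_k\sup_\Omega(\mu+W_k)/B$. Suppose that
$1=g_0>\dots>g_{N+1}>0$ and $(\DD g)_k\ge\nu_kg_k$ for $1\le k\le N$. Then
\[
\sup Bv_N\ge\frac{g_N-g_{N+1}}{c_1+\nu_0}.
\]
\end{lemma}

\begin{proof}
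Multiply \eqref{chain} by $v_k^-=\min(v_k,0)$, integrate, and sum by parts:
\[
\sum_k\int\Big(\rho_k|\nabla v_k^-|^2+c_{k+1}B(v_{k+1}^--v_k^-)^2\Big)
\le\int v_0^-\le0 .
\]
So the $v_k^-$ all equal one constant, which must be $0$.

Let $e>0$ be the first eigenfunction of $\Omega$, with $\int e=1$, and put
$m_k=\int_\Omega Bv_ke\ge0$. Since $v_k\ge0$, Green's formula gives
$\int_\Omega(-\Delta v_k)e\le\mu\int_\Omega v_ke$. Therefore
$(\DD m)_k+\delta_{k0}\le\nu_km_k$, and in particular $m_0\ge1/(c_1+\nu_0)$.

The sequence $d_k=m_k-m_0(g_k-g_{N+1})$ satisfies $d_0,d_{N+1}\ge0$ and
$(\DD d)_k\le\nu_kd_k$ for $1\le k\le N$. It cannot have a negative minimum, so
$d_N\ge0$.
\end{proof}

\subsection{Necessity in Theorem \ref{th2}(a)}
Suppose that \eqref{harn} fails. Since $|\partial_yV|\le B$, for every
$\kappa>0$ there is a box $\Omega$ with $A+E<\kappa B$ on $\overline\Omega$.

For integers $\xi\ge1$, the operators $P_\xi=-\Delta_t+AD_y^2+\xi^2V$ have
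compact resolvent, and $P_\xi\ge P_1\ge c>0$. Let $u_\xi$ solve $P_\xi u_\xi=2$,
and put $u=\sum_{\xi\ge1}e^{-\xi+i\xi x}u_\xi$. Then $Pu$ is analytic. By
uniqueness $u_\xi=\sum_{k\in\Z}v_{|k|}(t)e^{2iky}$ with real $v_k$. These
satisfy \eqref{chain} with $W_k=4k^2A+\xi^2E$, $\rho_0=1/2$, and $\rho_k=1$,
$c_k=\xi^2/4$ for $k\ge1$.

Fix $K\in\N$, and take $N=K\xi$ and $g_k=e^{-k/K}$. For $1\le k\le N$,
\[
(\DD g)_k\ge\frac{\xi^2}{4K^2}g_k,\qquad
\nu_k\le\frac{\mu}{\inf_\Omega B}+\kappa(4K^2+1)\xi^2 .
\]
So Lemma \ref{pos} applies if $\kappa$ is small and then $\xi$ is large. The
coefficient of $e^{i\xi x+2iK\xi y}$ in $u$ thus has supremum at least
$c_K\xi^{-2}e^{-2\xi}$. Since $K$ is arbitrary, $u$ is not analytic. \qed

\subsection{Proof of Theorem \ref{th3}}
The characteristic variety is the symplectic manifold
$\{\tau=0,\ \sin t_i=0\text{ for all }i,\ \eta\ne0\}$. The fields are the
$D_{t_i}$ and multiples of $D_y$ whose coefficients vanish there to order at
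least $r-1$. Hence all brackets of length less than $r$ vanish on it. The
bracket $\partial_{t_2}^{r-1}(\sin t_2)^{r-1}\eta$, of length $r$, vanishes
nowhere on it. This proves the assertion about the strata.

\emph{Regularity for $s\ge s_0$.} Choose $\phi=|\eta|$ for $|\tau|\le|\eta|$.
Outside this cone $p$ is elliptic. Inside it, \eqref{psi} and \eqref{R} give
\[
|R|\le CB\big(\eta^2|\theta\sin y|+\eta^2\theta^2+|\eta\theta|\big)+C
\le C\eps\big(p+B|\eta|^{2/s_0}\big)+C .
\]
By Young's inequality,
$B|\eta|^{2/s_0}\le(\sin t_1)^{2(q-1)}\eta^2+|\eta|^{2/r}$. Therefore
$|R|\le C\eps(p+\langle\zeta\rangle^{2/r})+C$ everywhere. The Fefferman--Phong
inequality and the estimate $\|v\|_{1/r}\le C\|v\|_\EE$ of \cite{RS} give
\eqref{form}. The rest of the proof of Theorem \ref{th1} is unchanged.

\emph{Failure for $s<s_0$.} The operator $P$ has compact resolvent, and by
Bony's maximum principle \cite{Bo} its kernel consists of the constants. By the
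Fredholm alternative there is a unique smooth $u$ with
\[
Pu=2\cos y,\qquad u(t,y+\pi)=-u(t,y).
\]
It is real and even in $y$. Write $u=\sum_{k\ge0}2j^{-1}v_k(t)\cos jy$, where
$j=2k+1$. Since
$\sin y\,\partial_ye^{ijy}=\frac j2(e^{i(j+1)y}-e^{i(j-1)y})$, the $v_k$ satisfy
\eqref{chain} with $\rho_k=1/j$, $W_k=j^2A$ and $c_k=k/2$.

For large $N$ define $\delta$ by $\delta^{q-1}=N^{1/r-1}$, so that
$\delta\ge N^{-1/r}$, and let
\[
\Omega=\{\delta<t_1<2\delta,\ |t_i|<N^{-1/r}\text{ for }i\ge2\}.
\]
On $\Omega$ we have $B\ge c\delta^{2(l-1)}$ and $\mu+W_k\le CN^{2/r}$ for
$k\le N$. Hence $\nu_k\le C_0^2N^{2/s_0}/j$. Take $g_k=j^{-M}$ with
$M=C_0N^{1/s_0}+1$. For $k\ge1$ put $x=2/j$. Since
$1\pm x/2\ge(1\pm x)^{1/2}$,
\[
\frac{(\DD g)_k}{g_k}\ge\frac j4\Big((1+x)^{\frac12-M}+(1-x)^{\frac12-M}-2\Big)
\ge\frac{M^2-\frac14}{j}\ge\nu_k .
\]
Lemma \ref{pos} yields $\sup v_N\ge\exp(-CN^{1/s_0}\log N)$. So $u\notin G^s$
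for $s<s_0$. \qed

\section{A necessary condition and the proof of Theorem \ref{th2}(b)}

\subsection{The model operators}
Fix $k\ge1$. Let $\HH$ be the Hilbert space of functions on $\R$ with norm
$\|v\|^2=\int(|v'|^2+(1+s^{2k})|v|^2)\,ds$. For $w\in\C$ and
$\sigma\in\Gamma=\{\sigma\ne0:|\arg\sigma|<\pi/8\}$ consider
\[
L(w,\sigma)=-\partial_s^2+\sigma^2Q_2(s,w)+Q_0(s,w):\HH\to\HH' .
\]
Here $Q_2$ and $Q_0$ are polynomials, nonnegative on $\R^2$, and $Q_2-s^{2k}$
and $Q_0$ have degree less than $2k$ in $s$. We assume that there is a real
$a\ne0$ such that, for each $\kappa>0$, a dilation in $s$ turns
$L(\kappa^{-a}w,\kappa\sigma)$ into a multiple of $L(w,\sigma)$. Put
\[
Z=\{w\in\C: L(w,1)\text{ is not injective}\}.
\]

\begin{lemma}\label{Z}
$L(w,\sigma)$ is invertible if and only if $w\sigma^a\notin Z$. The set $Z$ is
invariant under conjugation, has no real point, and has finitely many points in
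each horizontal strip.
\end{lemma}

\begin{proof}
$L$ is a compact perturbation of the coercive operator
$-\partial_s^2+\sigma^2s^{2k}$, so it is a holomorphic Fredholm family of index
zero. For real $w$ it is injective, since $\re\langle Lv,v\rangle>0$ for
$v\neq0$. Hence $Z$ is closed and discrete.

For fixed $\omega$, the set of $\sigma\in\Gamma$ where
$L(\omega\sigma^{-a},\sigma)$ is not invertible is discrete or all of $\Gamma$.
It is also a union of rays, so it is empty or all of $\Gamma$. This proves the
first assertion. Taking $w$ real, we see that $Z$ misses a conic neighborhood
of $\R\setminus0$. The symmetry holds because $Q_2$ and $Q_0$ are real.
\end{proof}

\begin{proposition}\label{nec}
Let $g\in L^2(\R)$. For a sequence $h\to0$, let $U_h(w)$ be holomorphic
$\HH$-valued functions on discs exhausting $\C$, supported in intervals $I_h$
exhausting $\R$, with
\[
-\partial_s^2U_h+\sum_{j=0}^2q_j(hD_w)^jU_h
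+\sum_{j=0}^1r_j\partial_s(hD_w)^jU_h=e^{iw/h}g_h .
\]
The coefficients may depend on $s,w,h$. Assume that, locally uniformly in $w$,
\begin{itemize}
\item[(i)] $g_h\to g$ in $L^2$, and $q_2\to Q_2$, $q_0\to Q_0$,
$q_1,r_0,r_1\to0$ locally uniformly in $s$;
\item[(ii)] $|q_2-s^{2k}|+|q_1|+|q_0|+|r_0|^2+|r_1|^2\le s^{2k}/20+C$ on $I_h$,
for small $h$;
\item[(iii)] $h\log\|U_h(w)\|\le K|\im w|+o(1)$, with a fixed $K\ge1$.
\end{itemize}
Then $g\in L(w,1)\HH$ whenever $\im w<0$. Consequently, if such families exist
for all $g=s^ne^{-s^2}$, $n\ge0$, then $Z=\emptyset$.
\end{proposition}

\begin{proof}
Write $\theta=-\im w$.

\emph{Step 1: maximum points.} Let real functions $\Phi_h$ converge in $C^2$ to
$\Phi$ on a disc centered at $w_0$. Suppose that, along a subsequence,
$e^{-\Phi_h/h}\|U_h\|$ attains its maximum over the disc at $w_h\to w_0$.
Suppose also that $\sigma_0=-2i\partial_w\Phi(w_0)$ lies in $\Gamma$, with
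$|\sigma_0|>1/2$ and $w_0\sigma_0^a\notin Z$. We claim that
\begin{equation}\label{max}
\|U_h(w_h)\|\le Ce^{\theta(w_h)/h}.
\end{equation}

Put $\sigma_h=-2i\partial_w\Phi_h(w_h)$. By Taylor's formula,
$e^{-i\sigma_h(w-w_h)/h}U_h(w)$ has norm $O(\|U_h(w_h)\|)$ for
$|w-w_h|\le\sqrt h$. Cauchy's inequalities give, in $\HH$,
\[
(hD_w)^jU_h(w_h)=\sigma_h^jU_h(w_h)+O(\sqrt h)\|U_h(w_h)\|,\qquad j\le2 .
\]
If \eqref{max} fails, then along a subsequence the unit vectors
$v_h=U_h(w_h)/\|U_h(w_h)\|$ satisfy $L_hv_h\to0$ in $\HH'$, where
\[
L_h=-\partial_s^2+\sum q_j(s,w_h)\sigma_h^j+\sum r_j(s,w_h)\sigma_h^j\partial_s .
\]
Any weak limit of $v_h$ lies in $\ker L(w_0,\sigma_0)=0$. So $v_h\to0$ in $L^2$,
by compactness. But (ii) and $\re\sigma_h^2\ge|\sigma_h|^2/\sqrt2$ give
$\re\langle L_hv_h,v_h\rangle\ge c-C\|v_h\|_{L^2}^2$ with $c>0$. This
contradiction proves \eqref{max}.

\emph{Step 2: the exponential growth rate.} As in the theory of viscosity
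solutions, we take an upper limit. For $\theta>0$ put
\begin{gather*}
\psi(w)=\limsup_{h\to0,\ w'\to w}\max\{h\log\|U_h(w')\|,\theta(w')\},\\
\Psi(\theta)=\sup_{\im w=-\theta}\psi(w).
\end{gather*}
The function $\psi$ is upper semicontinuous, and it is subharmonic by Fatou's
lemma. Also $\theta\le\psi\le K\theta$. By the three lines theorem $\Psi$ is
convex. We claim that $\Psi(\theta)=\theta$.

Otherwise there is $\theta_1$ such that $\Psi(\theta)>\theta$ and
$1<\Psi'(\theta)\le K$ for $\theta\ge\theta_1$. Here $\Psi'$ is the right
derivative. Put $F(\theta)=\theta\Psi'(\theta)^a$ and $E=\{-\im w:w\in Z\}$. By
Lemma \ref{Z}, $E$ is closed and discrete. We first show that
\begin{equation}\label{FE}
F(\theta)\in E\qquad\text{for all }\theta>\theta_1 .
\end{equation}
By right continuity it suffices to treat points $\theta_0$ where $\Psi$ has a
second order Taylor expansion, since almost every point is of this kind. Choose
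a quadratic polynomial $\varphi$ with $\varphi(\theta_0)=\Psi(\theta_0)$ and
$\varphi\ge\Psi+(\theta-\theta_0)^2$ on a closed interval around $\theta_0$.

For $\nu>0$ let $\Phi_\nu=\varphi(\theta)+\nu(\re w)^2$. On the corresponding
strip, $\psi-\Phi_\nu$ attains its maximum at some $w_\nu=x_\nu-i\theta_\nu$.
This maximum tends to $0$ as $\nu\to0$, and it is at most
$-(\theta_\nu-\theta_0)^2-\nu x_\nu^2$. Hence
\[
\theta_\nu\to\theta_0,\qquad \nu x_\nu^2\to0,\qquad
\psi(w_\nu)\to\Psi(\theta_0)>\theta_0 .
\]
For $\sigma_\nu=-2i\partial_w\Phi_\nu(w_\nu)=\varphi'(\theta_\nu)-2i\nu x_\nu$
it follows that $\sigma_\nu\to\Psi'(\theta_0)$ and
$-\im(w_\nu\sigma_\nu^a)\to F(\theta_0)$.

Suppose $F(\theta_0)\notin E$. Fix $\nu$ so small that $\sigma_\nu\in\Gamma$,
$|\sigma_\nu|>1$, $w_\nu\sigma_\nu^a\notin Z$ and $\psi(w_\nu)>\theta_\nu$. Put
$\Phi=\Phi_\nu+|w-w_\nu|^2$. Then $\psi-\Phi$ has a strict local maximum at
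$w_\nu$. So, along a subsequence, the maximum points $w_h$ of
$e^{-\Phi/h}\|U_h\|$ on a small closed disc tend to $w_\nu$, and
$h\log\|U_h(w_h)\|\to\psi(w_\nu)>\theta_\nu$. This contradicts \eqref{max} and
proves \eqref{FE}.

If $a>0$, then $F$ is strictly increasing. If $a<0$, then $F$ has only downward
jumps and $F\ge K^a\theta\to\infty$, so $F$ takes all large values. In both
cases its range is uncountable, contrary to \eqref{FE}. Thus $\psi=\theta$.

\emph{Step 3: passage to the limit.} Put $\tilde U_h=e^{-iw/h}U_h$. Suppose that
$\|\tilde U_h(w_h')\|\to\infty$ along a subsequence, where
$w_h'\to w_0\notin Z$ and $\im w_0<0$. Take $\Phi_h=\theta+|w-w_h'|^2$. By Step
2, the maximum points of $e^{-\Phi_h/h}\|U_h\|$ on a small disc tend to $w_0$.
The maxima tend to infinity, which contradicts \eqref{max} with $\sigma_0=1$.

So $\tilde U_h$ is locally bounded in $\{\im w<0\}\setminus Z$. By the maximum
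principle it is locally bounded in the whole lower half-plane. Then
$(hD_w)^j\tilde U_h\to0$ there for $j\ge1$, and any weak limit $v$ of
$\tilde U_h(w)$ solves $L(w,1)v=g$.

Finally, if $Z\ne\emptyset$, Lemma \ref{Z} gives $w\in Z$ with $\im w<0$. A null
vector $v_0\ne0$ of $L(w,1)$ satisfies $\int gv_0=0$ for all $g$ in the range.
The functions $s^ne^{-s^2}$ are total in $L^2$, so they cannot all lie in it.
\end{proof}

\subsection{Construction of the families}\label{s:fam}
Let $G$ be a continuous linear map from a Banach space into
$C^\infty(\Omega)$, $0\in\Omega$, such that every $Gf$ is analytic near $0$. The
closed convex symmetric sets
\[
\{f:|\partial^\beta Gf(z)|\le n^{|\beta|+1}\beta!\text{ for all }\beta
\text{ and }|z|<1/n\}
\]
cover the space. By Baire's theorem, all $Gf$ extend holomorphically to one
polydisc and are bounded there by $C\|f\|$.

We use this when $G$ is an $L^2$ bounded solution operator for $P$, acting on
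bounded holomorphic functions on a fixed complex neighborhood. By
hypoellipticity and the closed graph theorem, each $C^\infty$ seminorm of $Gf$
is bounded by a $C^N$ norm of $f$. Our data will have size $e^{O(\lambda)}$ in
the complex domain, and $C^N$ norms of polynomial growth in a large parameter
$\lambda$. So the solutions $u_\lambda(t,y)$ and their gradients are
$e^{O(\lambda)}$ on a fixed polydisc and $O(\lambda^C)$ at its real points. The
two constants theorem in half-discs gives
\begin{equation}\label{two}
|u_\lambda|+|\nabla u_\lambda|\le\lambda^Ce^{K\lambda|\im y|}
\qquad\text{for small }t\in\R,\ y\in\C .
\end{equation}

Let $\eps=c\lambda^{-1/(k+1)}$ and $h=c'\lambda^{\alpha-1}$, with $0<\alpha<1$.
Let $\chi\in C_0^\infty(-t_0,t_0)$ equal $1$ near $0$, and set
\[
t=\eps s,\qquad y=\frac{w}{\lambda h},\qquad
U_h=\chi(t)e^{-\lambda t^{2k+2}}u_\lambda(t,y).
\]
Then $D_y=\lambda hD_w$, and \eqref{two} gives (iii). For bounded $w$, the terms
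in the equation for $U_h$ that contain derivatives of $\chi$ are exponentially
small in $\lambda$. Since $1/h=o(\lambda)$, they contribute $o(1)$ to $g_h$. The
factor $e^{-\lambda t^{2k+2}}$ replaces $\partial_s$ by
$\partial_s+Ct^{k+1}s^k$. The resulting terms tend to zero locally uniformly,
and they are admissible in (ii) if $t_0$ is small. So it is enough to check (i)
for the rescaled equation of $u_\lambda$, and (ii) with a constant
$O(t_0)+o(1)$, or any small constant, in place of $1/20$.

\subsection{Necessity in Theorem \ref{th2}(b)}
If \eqref{harn} fails, it fails in every neighborhood of some circle, say
$t=0$. Write $A=a_0t^{2k}(1+O(t))$ with $a_0>0$, and $V=t^{2l}v$ with $v\ge0$
and $v(0,\cdot)\not\equiv0$. Since $|\partial_yV|\le Ct^{2l}$, we must have
$l<k$, and $v(0,\cdot)$ must have a zero. After a translation,
\[
v(t,y)=v_0y^{2n}(1+O(y))+O(t),\qquad v_0>0,\ n\ge1 .
\]
For $\lambda\in\N$ define $\eps$ by $a_0\lambda^2\eps^{2k+2}=1$. Put
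$\alpha=1/(4n(k+1))$ and $h=\lambda^{\alpha-1}$. Choose positive integers $\xi$
with $v_0\eps^{2l+2}\xi^2\lambda^{-2n\alpha}\to1$. Then $\xi=o(\lambda)$,
because $l<k$.

Suppose that $P$ is globally analytic hypoelliptic. Let $G$ be its inverse on
functions of mean zero, and let $g=s^je^{-s^2}$. Define $u_\lambda$ by
\[
G\big(\eps^{-2}g(\eps^{-1}\sin t)e^{i\lambda y+i\xi x}\big)
=u_\lambda(t,y)e^{i\xi x}.
\]
Since $\eps^{-2}+\xi=O(\lambda)$, Section \ref{s:fam} applies. After
multiplication by $\eps^2$, the rescaled equation has $q_1=r_0=r_1=0$ and
\[
q_2=s^{2k}(1+O(t)),\qquad
q_0=(w^{2n}+o(1))s^{2l}+O(\eps\lambda^{2n\alpha}|s|^{2l+1}).
\]
Here $\eps\lambda^{2n\alpha}\to0$. So Proposition \ref{nec} applies with
$Q_2=s^{2k}$, $Q_0=w^{2n}s^{2l}$ and $a=-(l+1)/(n(k+1))$, and it gives
$Z=\emptyset$.

However, since $l<k$, the minimum $\mu$ of $\int(|f'|^2+s^{2k}|f|^2)$ subject to
$\int s^{2l}|f|^2=1$ is attained. The roots of $w^{2n}=-\mu$ lie in $Z$, a
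contradiction. \qed

\section{Proof of Theorem \ref{th4}}\label{s:two}

\subsection{A normal form}
Let $z_0$ have type $k+1\ge2$. By \textbf{(H)}, some field is nonzero at $z_0$.
Complete the square in $p$ and straighten the resulting vector field. This gives
coordinates $(t,y)$ centered at $z_0$ in which $p=\rho(\tau^2+A_0\eta^2)$ with
$\rho>0$. If $X_j=\alpha_jD_t+\beta_jD_y$, then $\sum\alpha_j\beta_j=0$ and
$\sum\beta_j^2=\rho A_0$.

The fields generate the same module as $D_t$ and the $\beta_jD_y$. By induction,
their brackets of length at most $i$ generate the same module as $D_t$ and the
$(\partial_t^n\beta_j)D_y$ with $n<i$. So $A_0(\cdot,y)$ vanishes at $t$ to
order exactly $2(m(t,y)-1)$. The coefficient of $\partial_y$ in $P$ is
$\sum\beta_j(\partial_t\alpha_j-\partial_y\beta_j)=O(A_0^{1/2})$.

Apply the Weierstrass preparation theorem to $A_0$. Remove the term of degree
$2k-1$ by a substitution $t\mapsto t-\bar t(y)$. Up to a positive analytic
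factor, $P$ becomes
\begin{gather*}
\tilde P=-\partial_t^2-A\partial_y^2+c_0A\partial_t\partial_y
+c_1\partial_t+c_2\partial_y,\qquad c_2^2\le CA,\\
A=e(t,y)\Big(t^{2k}+\sum_{i=2}^{2k}a_i(y)t^{2k-i}\Big),\qquad e>0,\quad a_i(0)=0 .
\end{gather*}
The nearby points of type $k+1$ are those where $t=0$ and all $a_i(y)=0$. Thus
$z_0$ is a M\'etivier point if and only if some $a_i\not\equiv0$.

If all $a_i\equiv0$, the characteristic variety near $z_0$ is $\{t=\tau=0\}$,
a symplectic Poisson stratum of codimension two. \=Okaji's theorem, in the form
proved in \cite{CoHa}, says that a sum of squares satisfying \textbf{(H)} is
microlocally analytic hypoelliptic at the points of such a stratum. Hence (i)
implies (ii). Clearly (ii) implies (iii).

\subsection{A singular solution near a M\'etivier point}
Let $z_0$ be a M\'etivier point. Put
$\gamma=\min_i(\operatorname{ord}_0a_i)/i$ and
\begin{equation}\label{Q}
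Q(s,w)=\lim_{\eps\to0}\frac{A(\eps s,\eps^{1/\gamma}w)}{e(0)\eps^{2k}}
=s^{2k}+\sum_{i=2}^{2k}b_iw^{i\gamma}s^{2k-i}.
\end{equation}
This is a polynomial, nonnegative on $\R^2$, and not all $b_i$ vanish. For the
largest $i$ with $b_i\ne0$, nonnegativity forces $i\gamma$ to be even. So
$\gamma\ge1/k$, and $\alpha=1/((k+1)\gamma)$ is less than $1$.

At real points $|c_2|\le C(|t|+|y|^\gamma)^k$. Hence every monomial $t^iy^j$ of
$c_2$ has $i+j/\gamma\ge k$, and the same bound holds at complex points.

On a small neighborhood $\Omega$ of $z_0$, the energy estimate and Poincar\'e's
inequality in $t$ give $\|v\|_0\le C\|P^*v\|_0$ for $v\in C_0^\infty(\Omega)$. So
$\tilde P$ has a bounded right inverse $G$ on $L^2(\Omega)$. Suppose that $Gf$ is
analytic near $z_0$ for every $f$ analytic near $\overline\Omega$. For
$g=s^ne^{-s^2}$ apply Section \ref{s:fam} to
\begin{gather*}
u_\lambda=G\big(\eps^{-2}g(t/\eps)e^{i\lambda y}\big),\\
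e(0)\lambda^2\eps^{2k+2}=1,\qquad h=(\lambda\eps^{1/\gamma})^{-1}.
\end{gather*}
For bounded $w$, the rescaled operator $\eps^2\tilde P$ has $q_0=0$,
$r_0=O(\eps)$ and
\begin{align*}
q_2&=\eps^2\lambda^2A
=\frac{e(t,y)}{e(0)}\big(Q(s,w)+o(1)\langle s\rangle^{2k-2}\big),\\
q_1&=i\eps^2\lambda c_2=O(\eps\langle s\rangle^k),\\
|r_1|&=|\eps\lambda c_0A|\le C|t|^k|s|^k+O(\eps^k).
\end{align*}
So Proposition \ref{nec} applies with $Q_2=Q$, $Q_0=0$ and $a=\alpha$. It gives
$Z=\emptyset$, contrary to Proposition \ref{eig} of the Appendix. Hence there is
a smooth $u$, not analytic at $z_0$, with $Pu$ analytic near $z_0$.

\subsection{A global singular solution}
M\'etivier points are isolated points of the analytic sets $\{m\ge j\}$, so they
are locally finite. By \=Okaji's theorem, $u$ is analytic on
$\Omega\setminus z_0$ if $\Omega$ is small.

We now use the gluing argument of \cite{T2,BC}. The first cohomology of the
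sheaf of real analytic functions on $M$ vanishes \cite{Ca,Gr}. So $u=f_1-f_2$ on
$\Omega\setminus z_0$, with $f_1\in C^\omega(\Omega)$ and
$f_2\in C^\omega(M\setminus z_0)$. Let $v=u-f_1$ on $\Omega$ and $v=-f_2$ on
$M\setminus z_0$. Then $Pv\in C^\omega(M)$, but $v$ is not analytic at $z_0$.
Thus (iii) implies (i). \qed

\appendix
\section{Existence of nonlinear eigenvalues}

\begin{proposition}\label{eig}
Let $Q$ be a polynomial of the form on the right of \eqref{Q}, with $\gamma>0$,
nonnegative on $\R^2$, and with not all $b_i$ zero. Then for some $w\in\C$ the
equation $v''=Q(s,w)v$ has a nonzero solution in $\HH$.
\end{proposition}

We use the Liouville--Green theorem \cite[Chapter 6]{Ol} in the following form.
Let $\re\sqrt V>0$ on a possibly unbounded interval, let $S'=\sqrt V$, and
suppose that
\[
\delta=\sup|V'V^{-3/2}|+\int|V^{-1/4}(V^{-1/4})''|\,ds
\]
is small. Then $v''=Vv$ has two solutions, given by uniformly convergent
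Volterra series, with
\begin{equation}\label{LG}
v=V^{-1/4}e^{\pm S}(1+O(\delta)),\qquad v'=\pm V^{1/4}e^{\pm S}(1+O(\delta)).
\end{equation}

For a nonconstant polynomial $V\ge0$, let $S=\int_0^s\sqrt V$. Let $v_\pm$ be the
solutions with $v_\pm\sim V^{-1/4}e^{\mp S}$ as $s\to\pm\infty$. They are
positive and monotone, so
\[
T(V)=\tfrac12(v_+v_-'-v_+'v_-)>0 .
\]
This number is unchanged when $V(s)$ is replaced by $\kappa^2V(\kappa s+s_1)$,
$\kappa>0$.

For $V=s^{2l}$ put $\nu=1/(2l+2)$. Then $v_-(s)=v_+(-s)$, and
$v_+=(4\nu s/\pi)^{1/2}K_\nu(s^{l+1}/(l+1))$ for $s>0$. The expansion of the
Bessel function $K_\nu$ at $0$ gives the known value (compare \cite{V})
\[
C_l:=T(s^{2l})=-\frac\nu\pi\,\Gamma(\nu)\Gamma(-\nu)=\frac1{\sin(\pi/(2l+2))}.
\]

\begin{lemma}\label{lim}
Let $q\ge0$ be a nonconstant polynomial whose real zeros $s_i$ have orders
$2l_i$. Then $T(\Lambda^2q)\to\prod_iC_{l_i}$ as $\Lambda\to+\infty$.
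\end{lemma}

\begin{proof}
Where $V>0$, associate with a solution $v$ the vector
\[
\mathbf a[v]=\tfrac12e^{-S}\big(V^{1/4}v+V^{-1/4}v',\ V^{1/4}v-V^{-1/4}v'\big).
\]
For $s'<s''$, let $M_V(s',s'')$ be the matrix carrying its value at $s'$ to its
value at $s''$. On an interval where \eqref{LG} holds,
\begin{equation}\label{out}
M_V(s',s'')=\diag\big(1,e^{-2(S(s'')-S(s'))}\big)+O(\delta).
\end{equation}
Apply \eqref{LG} on distant half-lines, and use the constancy of the Wronskian.
We find that $\mathbf a[v_-]$ tends to $(1,0)$ at $-\infty$ and to $(T(V),0)$ at
$+\infty$. Likewise $e^{2S}\mathbf a[v_+]$ tends to $(0,T(V))$ at $-\infty$ and
to $(0,1)$ at $+\infty$. Therefore
\begin{equation}\label{tot}
M_V(-s,s)\to\diag(T(V),0)\qquad\text{as }s\to\infty .
\end{equation}

Now let $V=\Lambda^2q$, with $q\sim q_i(s-s_i)^{2l_i}$ near $s_i$. For large $R$
let $J_i$ be the interval $|s-s_i|\le R(\Lambda^2q_i)^{-1/(2l_i+2)}$. Rescaling
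shows that the matrix across $J_i$ tends to $M_{s^{2l_i}}(-R,R)$ as
$\Lambda\to\infty$. On the complementary intervals \eqref{out} holds with
$\delta=O(R^{-2}+\Lambda^{-1})$. Write $M_V(-s,s)$ as the product of these
matrices. Let $s$, then $\Lambda$, then $R$ tend to infinity, and use
\eqref{tot} for $V$ and for each $s^{2l_i}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eig}]
For $s\ge s_w=C(1+|w|)^\gamma$, with $C$ large, we have $\re\sqrt Q>0$ and a
convergent expansion $\sqrt Q=\sum_{i\ge0}d_iw^{i\gamma}s^{k-i}$. Only integer
powers of $w$ occur. Let $\Theta(s,w)$ be the termwise primitive in $s$, with
$\log s$ as the primitive of $1/s$.

By \eqref{LG} there is a unique solution $f_+(s,w)\sim Q^{-1/4}e^{-\Theta}$ as
$s\to+\infty$, and it is entire in $w$. By \eqref{LG} at $s_w$ and Gronwall's
inequality on $[0,s_w]$, its Cauchy data at $s=0$ have finite order in $w$.
Define $f_-$ in the same way after the reflection $s\mapsto-s$. Then
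$W(w)=\frac12(f_+f_-'-f_+'f_-)$ is entire of finite order. A zero of $W$ gives
the required solution.

Suppose that $W$ has no zero. By Hadamard's theorem $W=e^\Pi$ with $\Pi$ a
polynomial, which we may take real. We have $W(0)=C_k$. Put $q=Q(\cdot,1)$ and
$\mu=(k+1)\gamma$. For $w>0$, homogeneity shows that
$T(Q(\cdot,w))=T(w^{2\mu}q)$, and that $\Theta-\int_0^s\sqrt Q$ is a linear
combination of $w^\mu$ and $w^\mu\log w$. The same holds after reflection. Hence
\[
\log T(w^{2\mu}q)=\Pi(w)+w^\mu(c+c'\log w),\qquad w>0 .
\]
By Lemma \ref{lim} the left side has a finite limit as $w\to\infty$. So the right
side is the constant $\Pi(0)$, and
\begin{equation}\label{prod}
C_k=\prod_iC_{l_i},
\end{equation}
where the $2l_i$ are the orders of the real zeros of $q$.

The sequence $C_l$ is strictly increasing, and $C_1=\sqrt2$. So the product is
not empty. If it had one factor, then $q=(s-s_1)^{2k}$. Since $q$ has no term of
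degree $2k-1$, this would mean $q=s^{2k}$, which is excluded. So there are at
least two factors.

Extend the $2$-adic valuation to the algebraic numbers, with $\val2=1$. Up to a
root of unity, $2/C_l$ equals $1-\omega$, where $\omega$ is a primitive root of
unity of order $2l+2$. The valuation of $1-\omega$ is $1/(l+1)$ if $l+1$ is a
power of two, and $0$ otherwise. Thus
\[
\val C_1=\tfrac12,\qquad \tfrac34\le\val C_l\le1\quad(l\ge2).
\]
So \eqref{prod} forces exactly two factors, both equal to $C_1$. Then $C_k=2$,
so $k=2$ and $Q=(s^2-bw^{2\gamma})^2$ with $b>0$ and $2\gamma\in\N$.

The proposition is therefore proved for every $Q$ not of this form. In
particular it holds for $(s^2+w)^2$; let $w_1$ be the value it provides. For the
remaining $Q$, take any root of $-bw^{2\gamma}=w_1$.
\end{proof}

\end{document}
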